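# Soliton resolution on the leads of a metric graph, and fast soliton splitting for all time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider solutions of the focusing cubic NLS on a half-line that stay bounded in $H^1$, with no boundary condition imposed. We prove that in every region $x\ge ct$ such a solution resolves into multisolitons and a remainder that tends to zero uniformly. This applies to all finite-energy solutions on metric graphs with finitely many edges. It also gives soliton resolution on the line for all $H^1$ data. We then show that the splitting of a fast soliton at a vertex, previously known for times of order $\log v$, persists for all time. For the repulsive delta potential we prove the conjecture of Holmer, Marzuola and Zworski: the transmission rate exists and equals the quantum rate up to $O(v^{-2})$.

## 1. Introduction

We study

$$iu_t+\tfrac12u_{xx}+|u|^2u=0\tag{1.1}$$

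on the edges of a metric graph. In general the vertices destroy integrability.

### 1.1. Previous results

**Fast solitons.** Holmer, Marzuola and Zworski [HMZ] sent a soliton of amplitude $1$ and velocity $v\gg1$ into a potential $q\delta_0$, with $q/v>0$ fixed. They showed that it splits according to linear scattering theory, for times of order $\log v$. Their error in the transmitted mass is slightly worse than $v^{-1/2}$. They conjectured that the following limit exists and satisfies

$$\lim_{t\to\infty}\frac12\int_0^\infty|u|^2\,dx=\frac{v^2}{v^2+q^2}+O(v^{-2}).\tag{1.2}$$

Adami, Cacciapuoti, Finco and Noja [ACFN] proved the splitting on a star graph and asked whether the logarithmic time scale can be extended. The results for attractive deltas [DH] and other potentials [HM] are also confined to logarithmic times. Perelman [P] reached $t=\infty$ for nonlinearities that are $L^2$-critical at zero, where the outgoing waves disperse.

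**Global results with a defect.** For (1.1) these cover even data, for which the delta problem is integrable [DP], small localized data [MMS], and orbital stability of slow solitons [CN].

**Soliton resolution.** On the line it is known for data in weighted spaces under spectral assumptions [BJM, WCF]. The defocusing equation has recently been treated for all $L^2$ data [C]. On the half-line, the method of [FIS] needs information on the large-time behaviour of the boundary values, which is hard to obtain in the focusing case (see [AK]). For non-integrable equations in higher dimensions, see [T, HJW] and their references.

### 1.2. Soliton resolution

A *half-line solution* is a bounded continuous map $u:[0,\infty)\to H^1(0,\infty)$ that solves (1.1) in distributions for $t,x>0$.

On a graph with finitely many edges and self-adjoint vertex conditions, a *solution* is understood to be continuous in the form domain and to conserve mass and energy, as in [ACFN]. It is then bounded in $H^1$ by the Gagliardo–Nirenberg inequality. So its restriction to each infinite edge is a half-line solution.

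Write $z=\xi+i\eta$, $\mathbb C_+=\{\eta>0\}$ and $\mathbb C_{++}=\{\xi>0,\ \eta>0\}$. Let $a_w(z)$ be the Zakharov–Shabat Jost determinant of $w$, defined in §2. A nonzero $w\in H^1(\mathbb R)$ is a *multisoliton of velocity $\sigma$* with *spectrum* $\{z_j\}$ if

$$a_w(z)=\prod_j\frac{z-z_j}{z-\bar z_j},\qquad z_j\in\mathbb C_+\text{ distinct},\quad \operatorname{Re}z_j=\sigma .$$

One point $\sigma+i\eta$ gives $\eta e^{i\sigma x+i\gamma}\operatorname{sech}\eta(x-y)$. Finitely many points give the classical breathers, and infinitely many give uniform limits of these (Lemma 2.2).

**Theorem 1.** *Let $u$ be a half-line solution. There are an at most countable multiset $Z\subset\mathbb C_{++}$ and a measure $\mu_{\rm rad}$ on $(0,\infty)$ such that $\mu=\mu_{\rm rad}+\sum_{z\in Z}2\operatorname{Im}z\,\delta_z$ is finite and the following hold.*

*(a) If $\sigma>0$ and $\mu\{\operatorname{Re}=\sigma\}=0$, then $\int_{\sigma t}^\infty|u|^2dx\to\mu\{\operatorname{Re}>\sigma\}$ as $t\to\infty$.*

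*(b) Every sequence $t_k\to\infty$ has a subsequence along which*

$$\Big\|u(t_k)-w^0-\sum_{j\ge1}w^j(\cdot-x_k^j)\Big\|_{L^\infty(0,\infty)}\to0.\tag{1.3}$$

*Here $w^0$ is the weak limit of $u(t_k)$, and $\sum\|w^j\|_\infty<\infty$. The centres satisfy $x_k^j\to\infty$, $|x_k^i-x_k^j|\to\infty$ for $i\neq j$, and $x_k^j/t_k\to\sigma_j\in[0,\infty)$.*

- *If $\sigma_j>0$, then $w^j$ is a multisoliton of velocity $\sigma_j$. The spectra of these multisolitons partition $Z$.*
- *If $\sigma_j=0$, then $w^j$ is reflectionless of velocity zero: $a_{w^j}=e^{-ic/z}\prod_l\frac{z-i\eta_l}{z+i\eta_l}$ with $c\ge0$ and $\eta_l>0$.*

*(c) Suppose the points of $Z$ are simple. For each $\sigma\in\operatorname{Re}Z$ there is an exact solution $Q_\sigma$ on the line, which is a multisoliton with spectrum $Z\cap\{\operatorname{Re}=\sigma\}$, such that*

$$\lim_{t\to\infty}\Big\|u(t)-\sum_\sigma Q_\sigma(t)\Big\|_{L^\infty(ct,\infty)}=0\qquad\text{for every }c>0 .$$

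Parts (a) and (b) need no smallness, weight, symmetry or spectral assumption.

**Corollary.** *Let $u$ solve (1.1) on $\mathbb R$ with $u(0)\in H^1(\mathbb R)$. Then (1.3) holds in $L^\infty(\mathbb R)$, without $w^0$ and with centres in $\mathbb R$. Every $w^j$ is a multisoliton of velocity $\lim x_k^j/t_k$, and the spectra partition the zeros of $a_{u(0)}$. If these zeros are simple, then $u(t)-\sum_\sigma Q_\sigma(t)\to0$ in $L^\infty(\mathbb R)$.*

### 1.3. Fast solitons

Take a star graph with $N\geq2$ edges and fix a unitary $N\times N$ matrix $S$. For $u=(u_1,\dots,u_N)$ impose

$$u(0)+\frac{u'(0)}{iv}=S\Big(u(0)-\frac{u'(0)}{iv}\Big).\tag{1.4}$$

This is the general self-adjoint vertex condition, and $S$ is its scattering matrix at velocity $v$. It includes the Kirchhoff, $\delta$ and $\delta'$ conditions in the scaling of [ACFN], as well as attractive couplings.

Put $\ell=\log^2v$, $t_*=\ell/v$ and $\kappa_j=|S_{j1}|$. Let $x_0\ge\ell$, and let $u$ be a solution with

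$$\big\|u(-x_0/v)-e^{-ivx}\operatorname{sech}(x-x_0)\,\mathbf e_1\big\|_{H^1}\le v^2e^{-x_0}.$$

This covers the data of [HMZ] and [ACFN], with time shifted so that the collision occurs at $t=0$. In the next two theorems $v$ is large and constants depend only on $S$.

**Theorem 2.** *(a) For all $t\ge t_*$ and all $j$, $\ \big|\|u_j(t)\|_2^2-2\kappa_j^2\big|\le Cv^{-1/2}$.*

*(b) Let $\kappa_j>\frac12$, and extend $u_j$ by zero. For all $t\ge t_*$, the function $a_{u_j(t)}$ has a simple zero within $C\ell/v$ of $v+i(2\kappa_j-1)$. The multiset $Z$ of edge $j$ has a simple point $z_j$ in the same disc.*

*(c) If $\kappa_j>\frac12$, there is an exact soliton $\Sigma_j$ with spectrum $\{z_j\}$ such that*

$$\lim_{R\to\infty}\limsup_{t\to\infty}\|u_j(t)-\Sigma_j(t)\|_{L^\infty(R,\infty)}=o(1)\qquad\text{as }v\to\infty .$$

*If $\kappa_j\le\frac12$, the same holds with $\Sigma_j=0$.*

For example, on the Kirchhoff graph with three edges, a soliton of amplitude $\frac13+o(1)$ travels forever along each transmitting edge.

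**Theorem 3.** *Consider the repulsive delta condition: $u$ is continuous at the vertex and $\sum_ju_j'(0)=2qu(0)$, with $q/v>0$ fixed. Then $u(t)\to0$ locally uniformly, each limit $\lim_{t\to\infty}\|u_j(t)\|_2^2$ exists, and*

$$\sup_{t\ge t_*}\big|\|u_j(t)\|_2^2-2\kappa_j^2\big|\le Cv^{-2}.$$

*In particular $w^0=0$ in (1.3), and Theorem 2(c) holds with $R=0$.*

Here $S_{j1}=\frac2{N+2iq/v}-\delta_{j1}$. The case $N=2$ is the conjecture (1.2).

**What is not proved.** Outside Theorem 3 we do not describe the part $w^0$ that stays at the boundary. We obtain no rates in $t$. The radiation is described only by its uniform decay and its mass distribution.

**Method.** The main new estimate is Proposition 3.2. It says that the boundary cannot take back spectrum of positive velocity, and it follows from the maximum principle in the spectral parameter. It lets us construct an analogue of the spectral function $d$ of [FIS] with no decay of the boundary values. A Wronskian argument, modelled on the proof of the Mason–Stothers theorem, then identifies the profiles. Theorem 3 uses a Morawetz functional that is almost maximal just after the collision.

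## 2. Jost functions

### 2.1. Definitions

For $f\in L^2(\mathbb R)$ and $z\in\mathbb C_+$ consider

$$\psi_x=U\psi,\qquad U=\begin{pmatrix}iz/2&f\\-\bar f&-iz/2\end{pmatrix}.$$

Writing a solution as $e^{izx/2}m$ or as $e^{-izx/2}n$ gives

$$m_1'=fm_2,\quad m_2'=-izm_2-\bar fm_1;\qquad n_1'=izn_1+fn_2,\quad n_2'=-\bar fn_1.\tag{2.1}$$

The equations

$$m_1(x)=1-\int_x^\infty fm_2\,dy,\qquad m_2(x)=\int_x^\infty e^{iz(y-x)}\bar fm_1\,dy\tag{2.2}$$

can be solved by contraction where $\int_x^\infty|f|^2<\eta$. This gives a solution $m^f$, holomorphic in $z$, with $m^f(+\infty)=e_1$. Symmetrically there is $n^f$ with $n^f(-\infty)=e_2$.

Since $(|m|^2)'=2\eta|m_2|^2$ and $(|n|^2)'=-2\eta|n_1|^2$, both have norm at most $1$, and $|m^f|$ is nondecreasing in $x$. The components $m_2^f,n_1^f$ vanish at $\pm\infty$ and have $L^2$ norm at most $\|f\|_2/\eta$. By constancy of Wronskians, a solution $m$ bounded at $+\infty$ is a multiple of $m^f$, and a solution $n$ bounded at $-\infty$ is a multiple of $n^f$.

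Set $a_f=\det(m^f,n^f)$. Then

$$m^f(-\infty)=a_fe_1,\qquad m_1^f(x)=a_{f1_{(x,\infty)}},\qquad n_2^f(x)=a_{f1_{(-\infty,x)}}.$$

Integrating $\det(m^f,n^g)'=(f-g)m_2^fn_2^g+\overline{(f-g)}\,m_1^fn_1^g$ gives

$$|a_f-a_g|\le\eta^{-1}\|f-g\|_2(\|f\|_2+\|g\|_2).\tag{2.3}$$

For $f\in H^1$, iterating (2.2) and its mirror image gives, as $\eta\to\infty$,

$$(m^f,n^f)(x;i\eta)=I-\frac{L_f(x)}\eta+o(\eta^{-1}),\qquad L_f=\begin{pmatrix}\int_x^\infty|f|^2&-f\\-\bar f&\int_{-\infty}^x|f|^2\end{pmatrix}.\tag{2.4}$$

The error in the entry $m_1^f$ is at most $C\eta^{-2}$, with $C$ depending only on $\|f\|_{H^1(x,\infty)}$. This is because $\int_x^\infty f(y)\bar f(y+h)\,dy=\int_x^\infty|f|^2+O(h)$.

### 2.2. Spectral measures

The following is the trace formula for the mass; compare [KT]. Let $\mathcal A$ be the class of functions

$$A(z)=\prod_j\frac{z-z_j}{z-\bar z_j}\,\exp\Big(-i\int_{\mathbb R}\frac{d\nu(\lambda)}{z-\lambda}\Big),\qquad z_j\in\mathbb C_+,\quad\nu\ge0,$$

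for which $\mu_A=\nu+\sum2\operatorname{Im}z_j\,\delta_{z_j}$ has finite total mass $|\mu_A|$. We have $\mu_{AB}=\mu_A+\mu_B$ and

$$|A(z)-1|\le|\mu_A|/\eta,\qquad-\log|A(z)|=\int K(z,\lambda)\,d\mu_A(\lambda).\tag{2.5}$$

Here

$$K(z,\lambda)=\frac1{2\operatorname{Im}\lambda}\log\Big|\frac{z-\bar\lambda}{z-\lambda}\Big|\le\frac\eta{|z-\lambda|^2},$$

and $K=\eta/|z-\lambda|^2$ for real $\lambda$.

**Lemma 2.1.** *(i) Let $A$ be holomorphic in $\mathbb C_+$ with $|A|\le1$ and $A(i\eta)=1-M/\eta+o(1/\eta)$, where $M\geq 0$. Then $A\in\mathcal A$ and $|\mu_A|=M$.*

*(ii) Let $A,B\in\mathcal A$ and let $I$ be an open interval. Suppose that $|A|\le e^{C\eta}|B|$ on every bounded rectangle based on a compact subinterval of $I$, with $C$ depending on the rectangle. Then $\mu_A\ge\mu_B$ on $\{\operatorname{Re}\in I\}$.*

*Proof.* (i) The canonical factorization gives $-\log|A|=c\eta+\int K\,d\mu_A$ with $c\geq0$. For each $\lambda$ we have $\eta K(i\eta,\lambda)\to1$. Hence $c=0$, and $|\mu_A|\le M$ by Fatou's lemma. The zeros then have bounded height, and dominated convergence gives equality. The condition $A(i\infty)=1$ fixes the unimodular constant.

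(ii) The inequality compares the orders of the zeros. Moreover $\int K(\xi+i\eta,\lambda)\,d\xi=\pi\min(1,\eta/\operatorname{Im}\lambda)$. So $\mu_A|_{\mathbb R}$ is the weak limit of $-\pi^{-1}\log|A(\xi+i\eta)|\,d\xi$ as $\eta\downarrow0$. The term $C\eta$ disappears in this limit. ∎

In particular $|\mu_{a_f}|=\|f\|_2^2$ for $f\in H^1$, and for restrictions of such $f$ to half-lines.

### 2.3. Multisolitons

At a zero $z_0$ of $a_w$, define the *norming constant* $b^w\ne0$ by $n^w(0;z_0)=b^wm^w(0;z_0)$.

**Lemma 2.2.** *Let $w,\tilde w\in H^1(\mathbb R)$, with $|a_w|=1$ a.e. on $\mathbb R$. Suppose $a_{\tilde w}$ is a Blaschke product with simple zeros, each of which is a zero of $a_w$ with the same norming constant. Then*

$$\|w-\tilde w\|_\infty\le\tfrac12\big(\|w\|_2^2-\|\tilde w\|_2^2\big).$$

*In particular $\|w\|_\infty\le\frac12\|w\|_2^2$.*

*Proof.* Fix $x$ and put $\mathbf M=(m^w,n^w)$, and similarly $\tilde{\mathbf M}$. Their boundary values have columns of norm at most $1$ and unimodular determinant, so they are unitary.

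At each zero of $a_{\tilde w}$ the two matrices have the same kernel, so $\mathbf M\operatorname{adj}\tilde{\mathbf M}$ vanishes there. Hence $\mathbf M\tilde{\mathbf M}^{-1}$ is bounded and holomorphic with unitary boundary values, and is therefore a contraction. By (2.4), $L_w-L_{\tilde w}\ge0$. The off-diagonal entry of a nonnegative $2\times2$ matrix has modulus at most half its trace. ∎

The classical multisolitons realize any finite set of distinct zeros with any nonzero norming constants [FT]. Lemma 2.2 therefore justifies the description in §1.2. It also shows that a multisoliton is determined by its spectrum and norming constants.

Put $\theta(t,x;z)=zx/2-z^2t/4$. The soliton with spectrum $\{z_0\}$ and initial norming constant $b$ is

$$\frac{2(\operatorname{Im}z_0)\,B}{1+|B|^2},\qquad B=b\,e^{2i\theta(t,x;z_0)}.\tag{2.6}$$

## 3. The main estimate

Let $u$ be a half-line solution. We write $p=(t,x)$, $o=(0,0)$ and $m(p;z)=m^{u(t)}(x;z)$. Equation (1.1) is equivalent to $U_t-V_x+[U,V]=0$, where $f=u$ in $U$ and

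$$V=-\frac z2U+\frac i2\begin{pmatrix}|u|^2&u_x\\\bar u_x&-|u|^2\end{pmatrix}.$$

**Lemma 3.1.** *There is a continuous matrix $\Psi(p;z)$, entire in $z$, with $\Psi_x=U\Psi$, $\Psi_t=V\Psi$, $\Psi(o)=I$ and $\det\Psi=1$. Call $\Psi c$, for $c\in\mathbb C^2$, a Lax solution.*

*(i) The function $\psi=e^{i\theta}m$ is a Lax solution.*

*(ii) Along a segment of slope $dx/dt=\sigma$, any two Lax solutions satisfy*

$$\tfrac d{dt}\langle\chi,\tilde\chi\rangle=\langle H\chi,\tilde\chi\rangle,\qquad\|H\|\le\eta\big(|\xi-\sigma|+|u|\big).\tag{3.1}$$

*Proof.* Mollify $U$ and $V$ in time. The curvature of the mollified pair is $[U^\epsilon,V^\epsilon]-[U,V]^\epsilon$, which tends to zero locally in $C_tL^2_x$. Choose $x_*$ with $u_x(\cdot,x_*)\in L^1_{\rm loc}$. Solve the mollified $t$-equation on $x=x_*$, and then the $x$-equation.

The defect $\Psi^\epsilon_t-V^\epsilon\Psi^\epsilon$ vanishes at $x_*$ and solves the $x$-equation with source equal to the curvature times $\Psi^\epsilon$. So the defect tends to zero. The locally uniform limit of $\Psi^\epsilon$, normalized at $o$, is $\Psi$. It solves the $t$-equation on almost every vertical line.

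(ii) With $\sigma_3=\operatorname{diag}(1,-1)$,

$$U+U^*=-\eta\sigma_3,\qquad V+V^*=\xi\eta\,\sigma_3+\eta\begin{pmatrix}0&-iu\\i\bar u&0\end{pmatrix}.$$

These matrices are continuous. So $\langle\chi,\tilde\chi\rangle$ is $C^1$ and (3.1) holds.

(i) Let $e^{i\theta}\tilde m$ be the Lax solution with $\tilde m=m$ at time $0$. Then

$$\tilde m_t=\big[\operatorname{diag}(0,iz^2/2)+O(|u|+|u_x|)\big]\tilde m.$$

Fix $t$, and choose admissible vertical lines $x_j\to\infty$ on which $\int_0^t(|u|+|u_x|)\to0$. Then $\tilde m(t,x_j)\to e_1$. Taking the Wronskian with $m(t,\cdot)$ shows that $\tilde m=m$. ∎

**Proposition 3.2.** *Suppose $\|u(t)\|_2^2+\|u(t)\|_\infty\le\Lambda$ for all $t$, and let $R\ge1$. For $p=(t,x)$ and $p'=(t',x')$ with $T=t'-t>0$, put $\sigma=(x'-x)/T$ and $\Phi=\Psi(p')\Psi(p)^{-1}$. If $R^{-1}\le|\xi-\sigma|\le R$ and $0<\eta\le R$, then*

$$\|\Phi^{\pm1}\|\le\exp\big(\tfrac12\eta|\xi-\sigma|T+C\eta\big),\qquad C=C(\Lambda,R).\tag{3.2}$$

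*Consequently*

$$|m(p')|\le e^{C\eta}|m(p)|\ \text{ if }\xi>\sigma,\qquad|m(p)|\le e^{C\eta}|m(p')|\ \text{ if }\xi<\sigma.\tag{3.3}$$

What matters is that the error $C\eta$ is independent of $T$ and vanishes on the real axis.

*Proof.* Since $|e^{i\theta}|=e^{\eta(\xi t-x)/2}$, (3.3) follows by applying (3.2) to $\psi$. Also $\|\Phi\|=\|\Phi^{-1}\|$, because $\det\Phi=1$.

Fix the sign of $\xi-\sigma$, and let $\Omega_R$ be the corresponding closed rectangle. Put

$$\alpha=\eta|\xi-\sigma|,\qquad F=\log\|\Phi\|-\tfrac12\alpha T.$$

On $\Omega_{4R}$ the function $\alpha$ is harmonic, so $F$ is continuous and subharmonic. By (3.1), $F=0$ on the real axis. Below, constants depend only on $\Lambda$ and $R$.

*Step 1: reduction of order.* Parametrize the segment by elapsed time $s\in[0,T]$. Start from $p$ if $\xi>\sigma$, and from $p'$ otherwise. After multiplying $\psi$ by a constant,

$$|\psi(s)|=e^{\alpha s/2}g(s),\qquad g=|m|\le1.$$

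Let $\chi$ be a Lax solution with $|\chi(0)|=1$. Write $\chi=h\psi+\chi^\perp$ with $\chi^\perp\perp\psi$. The constant $\det(\psi,\chi)$ has modulus at most $1$, so $|\chi^\perp|\le|\psi|^{-1}$. By (3.1),

$$|h'|=\frac{|\langle H\chi^\perp,\psi\rangle|}{|\psi|^2}\le\frac{C\eta}{|\psi|^2}.$$

Since $|h(0)|\le1/g(0)$, we obtain

$$e^F\le\frac1{g(0)}+C\eta\int_0^T\frac{e^{-\alpha s}}{g(s)^2}\,ds+\frac{e^{-\alpha T}}{g(T)}.\tag{3.4}$$

*Step 2: a rough bound, uniform in $T$.* Fix $z_0\in\Omega_{2R}$ with $\eta_0=\operatorname{Im}z_0>0$. Let $\Delta\subset\Omega_{4R}$ be the disc with centre $z_0$ and radius $\eta_0/(8R^2)$. On $\Delta$ we have $\alpha\ge c\eta_0$, and $|\partial_s\log g|\le C\eta_0$ by (3.1).

Let $A_j\in\mathcal A$ be the function $m_1$ at the point $s=j/\eta_0$, so that $|\mu_{A_j}|\le\Lambda$. Then (3.4) gives

$$e^{F(z)}\le C\sum_{0\le j\le\eta_0T}e^{-cj}|A_j(z)|^{-2},\qquad z\in\Delta.$$

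For $z\in\Delta$ and every $\lambda$ we have

$$\eta_0K(z,\lambda)\le C\Big(1+\log^+\frac{\eta_0}{|z-\lambda|}\Big).$$

Indeed, $K\le4/\eta$ if $|z-\lambda|\ge\eta/2$, and $K\le\eta^{-1}\log(4\eta/|z-\lambda|)$ otherwise.

Take $\gamma=c'\eta_0\le1$ with $c'$ small. By (2.5) and Jensen's inequality, $|A_j|^{-2\gamma}$ is bounded by an average in $\lambda$ of $C(1+\eta_0/|z-\lambda|)$. Its mean over $\Delta$ is therefore at most $C$. Since $e^{\gamma F}$ is subharmonic and $\gamma\le1$,

$$e^{\gamma F(z_0)}\le C\sum_{j\ge0}e^{-c\gamma j}\le C/\gamma.$$

Thus $F\le C\eta^{-1}\log(C/\eta)\le C\eta^{-3/2}$ on $\Omega_{2R}$.

*Step 3: the maximum principle.* Let $[\xi_1,\xi_2]$ be the base of $\Omega_{2R}$. The function

$$\beta(\zeta)=|\zeta|^{-3/2}\sin\big(\tfrac32\arg\zeta\big)$$

is harmonic and nonnegative in the first quadrant. It vanishes for $\zeta>0$, and $\beta(i\eta)=\eta^{-3/2}/\sqrt2$. By Step 2,

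$$F(z)\le C\big[\beta(z-\xi_1)+\beta(\xi_2-\bar z)+\eta\big]$$

on $\partial\Omega_{2R}$. The two lower corners cause no difficulty, because $F\to0$ there and the right side is nonnegative. The inequality therefore holds inside. On $\Omega_R$ its right side is at most $C\eta$. ∎

## 4. Proof of Theorem 1

### 4.1. Profiles

A sequence $p_k=(t_k,x_k)$ is *escaping with slope* $\sigma\in[0,\infty]$ if $t_k,x_k\to\infty$ and $x_k/t_k\to\sigma$. It is *clean with limit $A$* if, in addition, $m(p_k;\cdot)\to Ae_1$ locally uniformly in $\mathbb C_+$. In that case the uniformity in (2.4) and Lemma 2.1(i) give

$$A\in\mathcal A,\qquad|\mu_A|=\lim_k\int_{x_k}^\infty|u(t_k)|^2dx.\tag{4.1}$$

Every escaping sequence has a subsequence along which $m(p_k;\cdot)$ converges and $u(t_k,x_k+\cdot)$ converges locally uniformly to a *profile* $w\in H^1(\mathbb R)$. The limit of $m(t_k,x_k+x)$ is then a bounded solution of (2.1) with potential $w$. Hence

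$$m(t_k,x_k+x;z)\to A_+(z)\,m^w(x;z)\tag{4.2}$$

for some holomorphic $A_+$. By a diagonal argument, if $R_k\to\infty$ slowly enough, then

$$(t_k,x_k+R_k)\text{ and }(t_k,x_k-R_k)\text{ are clean of slope }\sigma,\text{ with limits }A_+\text{ and }A_+a_w.\tag{4.3}$$

Fix once and for all a clean sequence $p_l^*$ of slope $0$, and call its limit $d$. Define

$$\mu=\mu_d|_{\{\operatorname{Re}>0\}},$$

and let $Z$ be the multiset of zeros of $d$ in $\mathbb C_{++}$.

**Lemma 4.1.** *Let $A$ be the limit of a clean sequence of slope $\sigma$. Then $\mu_A=0$ on $\{\operatorname{Re}<\sigma\}$, $\ \mu_A=\mu$ on $\{\operatorname{Re}>\sigma\}$, and $\mu_A\le\mu$ on $\{\operatorname{Re}>0\}$.*

*Proof.* Let $\sigma<\infty$. The slope of the segment from any fixed $p$ to $p_k$ tends to $\sigma$. So (3.3) gives

$$|A|\le e^{C\eta}|m(p)|\quad(\xi>\sigma),\qquad|m(p)|\le e^{C\eta}|A|\quad(\xi<\sigma),$$

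on bounded rectangles away from $\xi=\sigma$, with $C$ independent of $p$.

In the second inequality take $p=(0,y)$ with $y\to\infty$. This gives $1\le e^{C\eta}|A|$, so $\mu_A=0$ on $\{\operatorname{Re}<\sigma\}$ by Lemma 2.1(ii).

In the first inequality take $p=p_l^*$ with $l\to\infty$. This gives $\mu_A\ge\mu$ on $\{\operatorname{Re}>\sigma\}$. Exchanging the two sequences gives $\mu\ge\mu_A$ on $\{\operatorname{Re}>0\}$.

If $\sigma=\infty$, then $|m(p_k)|\ge|m(t_k,\sigma't_k)|$ for each finite $\sigma'$ and large $k$. The same argument gives $\mu_A=0$. ∎

Combining this with (4.3), a profile $w$ of slope $\sigma$ satisfies

$$\operatorname{supp}\mu_{a_w}\subset\{\operatorname{Re}=\sigma\},\qquad\mu_{A_+}+\mu_{a_w}\le\mu\ \text{ if }\sigma>0.\tag{4.4}$$

Thus $w=0$ if $\sigma=\infty$. In every case $a_w$ is $e^{-ic/(z-\sigma)}$ times a Blaschke product, or is $1$. Lemma 2.2 therefore gives $\|w\|_\infty\le\frac12\|w\|_2^2$.

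If $\sigma>0$ and $\mu\{\operatorname{Re}=\sigma\}=0$, all profiles of slope $\sigma$ vanish. Every sequence $(t_k,\sigma t_k)$ then has a clean subsequence. Now (4.1) and Lemma 4.1 prove **part (a)**.

### 4.2. The decomposition

Given $t_k\to\infty$, pass to a subsequence with $u(t_k)\rightharpoonup w^0$. Choose inductively $x_k^j\to\infty$, diverging from the earlier centres, so that along a further subsequence $\lim|u(t_k,x_k^j)|$ is at least half the supremum of all such limits. Stop if that supremum is zero. Take a diagonal subsequence, with profiles $w^j$ and slopes $\sigma_j$.

We have $\sum\|w^j\|_2^2\le\sup_t\|u(t)\|_2^2$, and hence $\sum\|w^j\|_\infty<\infty$. It follows that $u(t_k,y_k)\to0$ whenever $y_k\to\infty$ diverges from all the centres. Any other sequence $y_k$ has a subsequence that is bounded or stays within bounded distance of one centre. This proves (1.3).

Next we show that

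$$\operatorname{ord}_{z_0}d=\sum_{j\ge1}\operatorname{ord}_{z_0}a_{w^j}\qquad\text{for all }z_0\in\mathbb C_{++}.\tag{4.5}$$

Let $\eta_0=\operatorname{Im}z_0$. Choose $c\in(0,\operatorname{Re}z_0)$ with $\mu\{\operatorname{Re}=c\}=0$, and $J$ with $\sum_{j>J}\|w^j\|_2^2<\eta_0/4$. Only the indices $j\le J$ with $\sigma_j>c$ can contribute to (4.5).

Surround their centres by windows of radius $R_k$, where $R_k\to\infty$ slowly. Along a subsequence the windows have a fixed order, and their endpoints and $ct_k$ give clean sequences. We follow the limit from $x=+\infty$, where it is $1$, to $x=ct_k$. There its order at $z_0$ is $\operatorname{ord}_{z_0}d$, by Lemma 4.1. By (4.3), crossing window $j$ multiplies the limit by $a_{w^j}$. It remains to show that crossing a gap does not change the order.

In a gap, $|u|\le\eta_0/4$ for large $k$, by (1.3). Take $z$ near $z_0$ where the limit at the right end is nonzero. The ratio $r=m_2/m_1$ is $o(1)$ at that end, and it solves $r'=-izr-\bar u-ur^2$. Thus

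$$|r|'\ge\eta|r|-|u|(1+|r|^2).$$

Moving left, $|r|$ cannot reach $1$. Then $|r|'\ge\eta|r|-2|u|$, which gives $\|r\|_{L^2(\rm gap)}\le C$. Since $(\log m_1)'=ur$, the ratio of the limits at the two ends is bounded above and below in a punctured neighbourhood of $z_0$. This proves (4.5).

### 4.3. A second Jost solution

Let $\phi_l$ be the Lax solution equal to $e^{-i\theta}e_2$ at $p_l^*$. For fixed $p$ and large $l$, (3.2) gives

$$|\phi_l(p)|\le e^{C\eta}|e^{-i\theta(p)}|$$

on bounded subsets of $\mathbb C_{++}$ away from $\xi=0$. By Montel's theorem, a subsequence converges to a Lax solution $\phi=e^{-i\theta}n$, holomorphic in $\mathbb C_{++}$. It satisfies

$$|n(p;z)|\le e^{C\eta}\ \text{ uniformly in }p,\qquad\det(m,n)=d.\tag{4.6}$$

Since $m(p_l^*)\to de_1$, it follows that

$$n_2(p_l^*)\to1.\tag{4.7}$$

Along a subsequence of any escaping sequence we obtain, as in (4.2),

$$n(t_k,x_k+x)\to A_-n^w(x),\qquad|A_-|\le e^{C\eta},\qquad d=A_+a_wA_-.\tag{4.8}$$

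### 4.4. The profiles are multisolitons

Fix a profile $w$ of slope $\sigma\in(0,\infty)$. By (4.4), we must exclude multiple zeros of $a_w$ and a factor $e^{-ic/(z-\sigma)}$ with $c>0$. We treat $c$ as an order of vanishing.

Put $\zeta=-1/(z-\sigma)$. A half-plane $\operatorname{Im}\zeta>h$ corresponds to a disc tangent to $\mathbb R$ at $\sigma$. For $f$ bounded and holomorphic in such a half-plane, define

$$\operatorname{ord}_\sigma f=-\limsup_{y\to\infty}\,y^{-1}\log|f|\big|_{\zeta=iy}\in[0,\infty].$$

This is the exponent $c$ of the factor $e^{ic\zeta}$ in the canonical factorization of $f$ [dB, Ch. 1]. Therefore it is additive on products, and $|f|\le e^{-c(\operatorname{Im}\zeta-h)}\sup|f|$. We use the following consequences.

- The order of a sum is at least the smaller order, with equality if the two orders differ.
- $\operatorname{ord}_\sigma\dot f\ge\operatorname{ord}_\sigma f$, where the dot denotes $d/d\zeta$. This follows from Cauchy's estimate.
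- A lower bound on the order survives uniformly bounded limits.
- Nonzero functions holomorphic near $z=\sigma$ have order $0$.
- $\operatorname{ord}_\sigma A=\mu_A(\{\sigma\})$ for $A\in\mathcal A$.

The order of a vector is the least order of its components.

Let $\lambda$ be either $\sigma$ or a point of $\mathbb C_{++}$. We claim that

$$m(o),\quad n(o),\quad m^w(0),\quad n^w(0)\quad\text{all have order }0\text{ at }\lambda.\tag{4.9}$$

The transfer matrices and their inverses are entire, so these orders do not depend on the base point. For $n$ the claim then follows from (4.7). The other three vectors never vanish in $\mathbb C_+$. At $\lambda=\sigma$, use $\operatorname{ord}_\sigma m_1^f(x)\le\int_x^\infty|f|^2\to0$ as $x\to\infty$, and its mirror image.

For a constant vector $e$ and a constant linear form $\beta$, put

$$X_k=\det(e,n(o))\,\beta(m(p_k)),\qquad Y_k=\det(e,m(o))\,\beta(n(p_k)).$$

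By (4.6), these are uniformly bounded on a fixed half-plane in $\zeta$. By (4.2), (4.8) and (4.9), for generic $e$ and $\beta$ their limits $X,Y$ satisfy

$$\operatorname{ord}_\lambda X=\operatorname{ord}_\lambda A_+,\qquad\operatorname{ord}_\lambda Y=\operatorname{ord}_\lambda A_-.$$

Cramer's rule gives $d\,e=\det(e,n(o))\,m(o)-\det(e,m(o))\,n(o)$. Apply $\Psi(p_k)$ and write $\theta_k=\theta(p_k)$. We obtain

$$G_k:=e^{2i\theta_k}X_k-Y_k=d\cdot(\text{an entire function}).\tag{4.10}$$

Now consider

$$W_k=\frac{e^{-2i\theta_k}}{t_k}\big(Y_k\dot G_k-G_k\dot Y_k\big)=\frac{2i\dot\theta_kX_kY_k+\dot X_kY_k-X_k\dot Y_k}{t_k}.$$

The first expression shows that $\operatorname{ord}_\sigma W_k\ge\operatorname{ord}_\sigma d$, and that $\operatorname{ord}_\lambda W_k\ge\operatorname{ord}_\lambda d-1$ at interior points.

We have $2\dot\theta_k=(z-\sigma)^2(x_k-zt_k)$. So the second expression shows that

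$$W_k\to-i(z-\sigma)^3XY,$$

locally uniformly in $\mathbb C_{++}$ and boundedly on a half-plane in $\zeta$. The same lower bounds therefore hold for the orders of $A_+A_-$. Since $d=A_+a_wA_-$, we conclude that

$$\operatorname{ord}_\sigma a_w=0,\qquad\operatorname{ord}_\lambda a_w\le1\quad(\lambda\in\mathbb C_{++}).$$

So every nonzero profile of positive slope is a multisoliton. Together with §4.2, this proves **part (b)**.

### 4.5. Convergence to exact solutions

At a simple zero $z_j$ of $d$ we have $\phi=b_j\psi$ for a constant $b_j\ne0$. If $z_j$ is in the spectrum of a profile $w$, then $A_\pm(z_j)\neq0$ by (4.8). By (4.2) and (4.8),

$$b_j^w=b_j\,\frac{A_+(z_j)}{A_-(z_j)}\,\lim_ke^{2i\theta(p_k;z_j)}.\tag{4.11}$$

The limit is finite and nonzero. So $x_k-\sigma t_k$ is bounded, where $\sigma=\operatorname{Re}z_j$.

Assume now that $Z$ is simple, and fix $\sigma\in\operatorname{Re}Z$. By the last remark, (1.3) contains exactly one profile $w$ of slope $\sigma$. Its spectrum is $Z\cap\{\operatorname{Re}=\sigma\}=\{z_j\}$, and we may centre it at $x_k=\sigma t_k$. By Lemma 4.1 and (4.4),

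$$\mu_{A_+}=\mu|_{\{\operatorname{Re}>\sigma\}}+(\operatorname{ord}_\sigma A_+)\,\delta_\sigma.$$

We claim that $\operatorname{ord}_\sigma A_+=\frac12\operatorname{ord}_\sigma d$. Put $f^\#(z)=\overline{f(2\sigma-\bar z)}$; this operation preserves $\operatorname{ord}_\sigma$. Since $2\theta_k=\frac12t_k(\sigma^2-(z-\sigma)^2)$, we have $(e^{2i\theta_k})^\#=e^{-2i\theta_k}$. Then (4.10) gives

$$X_kX_k^\#=(Y_k+G_k)(Y_k+G_k)^\#.$$

Passing to the limit,

$$\operatorname{ord}_\sigma(XX^\#-YY^\#)\ge\operatorname{ord}_\sigma d=\operatorname{ord}_\sigma X+\operatorname{ord}_\sigma Y.$$

If the orders of $X$ and $Y$ differed, the left side would be twice the smaller one, a contradiction. This proves the claim.

Thus $A_+$ and $A_-=d/(A_+a_w)$ do not depend on the sequence. Put $\omega(t)=(e^{it|z_j|^2/2})_j$, and let $\Omega$ be the closure of $\omega(\mathbb R)$ in the compact product of circles. By (4.11) and Lemma 2.2, $w$ depends only on $\lim\omega(t_k)$.

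Every $\omega\in\Omega$ is a limit of $\omega(t_k)$ with $t_k\to+\infty$. So there are multisolitons $w_\omega$ such that $u(t_k,\sigma t_k+\cdot)\to w_\omega$ locally uniformly whenever $t_k\to\infty$ and $\omega(t_k)\to\omega$.

A diagonal argument shows that $\omega\mapsto w_\omega$ is continuous for locally uniform convergence. All the $w_\omega$ have the same $L^2$ norm and are bounded in $H^1$. The map is therefore continuous into $L^2$ and into $L^\infty$.

Set $Q_\sigma(t,x)=w_{\omega(t)}(x-\sigma t)$. It solves (1.1), being the bounded pointwise limit of $u(t+t_k,x+\sigma t_k)$ when $\omega(t_k)\to1$. In (1.3) the term of slope $\sigma$ may now be replaced by $Q_\sigma(t_k)$. The series converge uniformly, and $w^0$ and the terms of slope $0$ tend to zero on $x\ge ct_k$. Since the sequence $t_k$ was arbitrary, **part (c)** follows. ∎

**Proof of the Corollary.** Extract profiles on $\mathbb R$ as in §4.2. Infinite slopes are excluded by (4.4) and reflection. A Galilean boost makes any given finite slope positive, so §4.4 applies to every profile. Lemma 3.1(i) and its mirror image show that $a_{u(t)}$ is conserved. The proof of (4.5), run from $+\infty$ to $-\infty$, shows that the spectra partition the zeros of $a_{u(0)}$. If these zeros are simple, §4.5 applies to each velocity after a boost. ∎

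## 5. The collision

From now on $\varepsilon=1/v$, $\tau=vt$, $s=\operatorname{sech}$ and $s_\pm=s(x\pm\tau)$. Unlabelled norms are $L^2$ norms, and products of vectors are taken componentwise. *Negligible* means $O(v^{-k})$ for every $k$.

The energy has the form $\frac12\|u'\|^2-\frac12\|u\|_4^4+O(v|u(0)|^2)$. Its conservation gives, for all time,

$$\|u'\|\le Cv,\qquad\|u\|_\infty\le Cv^{1/2}.\tag{5.1}$$

Let $u^a$ be smooth and decaying, with $|u^a|\le C$. Suppose it satisfies (1.4) and solves (1.1) up to a residual $\mathcal R$. In the $L^2$ estimate for $r=u-u^a$ the term $|r|^2r$ drops out, so (5.1) gives

$$\tfrac d{dt}\|r\|\le Cv^{1/2}\|r\|+\|\mathcal R\|.\tag{5.2}$$

Fix a smooth cutoff $\chi$, supported in $[0,1]$ and equal to $1$ near $0$.

**Before the collision.** For $-x_0\le\tau\le-\ell$ take $u^a=(1-\chi)e^{i(1-v^2)t/2-ivx}s_+\mathbf e_1$, after multiplying $u$ by a constant phase. Then $\|\mathcal R\|\le Cve^\tau$, and (5.2) gives $\|r\|\le Cv^2e^\tau$. This is negligible at $\tau=-\ell$.

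**During the collision.** For $|\tau|\le\ell$ take

$$u^a=e^{i(1-v^2)t/2}\Big[Fe^{-ivx}+Ge^{ivx}+\frac{\varepsilon^2}4\Big((F^0)^2\overline{G^0}e^{-3ivx}+(G^0)^2\overline{F^0}e^{3ivx}\Big)+\varepsilon^2\chi(x)c(\tau)e^{ivx}\Big].$$

Here $F=F^0+\varepsilon F^1$ and $G=G^0+\varepsilon G^1$, with

$$F^0=s_+\mathbf e_1,\qquad G^0=s_-S\mathbf e_1,\qquad F^1=i\kappa_1^2\,s_+\Big(\int_{x-\tau}^\infty s^2\Big)\mathbf e_1,$$

$$G_j^1=g_j(\tau-x)+iS_{j1}s_-\Big[(\kappa_j^2-1)\,x\,s_-^2+\delta_{j1}\int_{\tau-x}^{\tau+x}s^2\Big],$$

$$g(\tau)=SF^1(\tau,0)+\tfrac i2s'(\tau)(I-S^2)\mathbf e_1.$$

Using $s''=s-2s^3$, one checks that

$$(\partial_\tau-\partial_x)F^1=i\big[\tfrac12F^0_{xx}-\tfrac12F^0+(|F^0|^2+2|G^0|^2)F^0\big],$$

$$(\partial_\tau+\partial_x)G^1=i\big[\tfrac12G^0_{xx}-\tfrac12G^0+(|G^0|^2+2|F^0|^2)G^0\big].$$

These identities cancel the terms of order one in $\mathcal R$ at frequencies $\pm v$. The third harmonics in $u^a$ cancel those at frequencies $\pm3v$.

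At $x=0$ we have

$$G^0=SF^0,\qquad G^1=SF^1+\tfrac i2(I+S)(F_x^0+G_x^0).$$

So (1.4) holds up to $O(\varepsilon^2)$. The last term of $u^a$ changes only the left side of (1.4), and we choose $c(\tau)$ to make (1.4) exact. Then $|c|+|c'|\le C\langle\tau\rangle e^{-|\tau|}$.

We also have $|F^1|\le Ce^{-|x+\tau|}\min(1,e^{2\tau})$ and $|G^1|\le C\langle\tau\rangle e^{-|x-\tau|}$, and the same bounds for their derivatives. Each remaining term of $\mathcal R$ carries a factor $\varepsilon$ and involves one of $F^1,G^0,G^1,c$. Therefore

$$\|\mathcal R\|\le C\varepsilon\langle\tau\rangle\min(1,e^{\tau/2}).$$

The two approximations differ negligibly at $\tau=-\ell$. Since $dt=\varepsilon\,d\tau$, (5.2) yields

$$\|r\|\le C\varepsilon^2\langle\tau\rangle^2\qquad(|\tau|\le\ell).\tag{5.3}$$

In particular, for some real $\gamma$,

$$\big\|u_j(t_*)-e^{i\gamma}S_{j1}e^{ivx}s(x-\ell)\big\|\le C\varepsilon\ell.\tag{5.4}$$

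**Lemma 5.1.** $\|u_j(t_*)\|^2=2\kappa_j^2+O(\varepsilon^2)$.

*Proof.* Let $\rho$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. At $\tau=\pm\ell$ the mass in $[0,2]$ is $O(\varepsilon^4\ell^4)$. We integrate

$$\frac d{dt}\int\rho|u_j|^2=\int\rho'\operatorname{Im}(\bar u_ju_j')$$

over $|\tau|\le\ell$, and insert $u=u^a+r$ on the right.

By the local mass identity for $r$, the part quadratic in $r$ contributes $O(\varepsilon^4\ell^4)$. After an integration by parts in $x$, the part linear in $r$ contributes at most $C\int e^{-|\tau|/2}\|r\|\,d\tau=O(\varepsilon^2)$.

In the part involving only $u^a$, the oscillating terms are negligible by integration by parts. Moreover

$$\operatorname{Im}(\overline{F^0}F^0_x)=\operatorname{Im}(\overline{G^0}G^0_x)=\operatorname{Re}(\overline{F^0}F^1)=0.$$

So this part equals

$$\iint\rho'\Big(|G_j^0|^2-|F_j^0|^2+2\varepsilon\operatorname{Re}(\overline{G_j^0}G_j^1)\Big)\,dx\,d\tau+O(\varepsilon^2).$$

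The function $\operatorname{Re}(\overline{G_j^0}G_j^1)$ is a constant multiple of $(ss')(\tau-x)$, whose integral is negligible. The total flux is therefore $2\kappa_j^2-2\delta_{j1}+O(\varepsilon^2)$. The initial mass is $2\delta_{j1}$ up to a negligible error. ∎

## 6. Proof of Theorem 2

Fix $j$ and write $\kappa=\kappa_j$. By [SY], the Jost determinant of $\kappa\operatorname{sech}$ is

$$a_\kappa(z)=\frac{\Gamma(y)^2}{\Gamma(y+\kappa)\Gamma(y-\kappa)},\qquad y=\frac{1-iz}2.$$

For $\frac12<\kappa\le1$ it has one simple zero in $\mathbb C_+$, at $i(2\kappa-1)$. For $\kappa\le\frac12$ it has none. It extends holomorphically across $\mathbb R$, so its measure has no real atoms. Stirling's formula gives $-\log a_\kappa(i\eta)=2\kappa^2/\eta+O(\eta^{-3})$.

On edge $j$ put $A_t(z)=m_1(t,0;v+z)$ for $t\ge t_*$, and $A_\infty(z)=d(v+z)$.

By (5.1), the rescaled solution $v^{-1}u_j(t/v^2,x/v)$ satisfies the hypothesis of Proposition 3.2 with $\Lambda$ independent of $v$. The rescaling divides the spectral parameter by $v$. Hence

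$$|A_t(z)|\le e^{C\eta/v}|m(t_*,0;v+z)|\qquad(|z|\le v/4,\quad t_*\le t\le\infty).$$

Estimate $m_1(t_*,0)$ by (2.3) and (5.4). Estimate $m_2(t_*,0)$ by (2.2), splitting the integral at $\ell/2$. This gives

$$|A_t(z)|^2\le e^{C\eta/v}\Big[\Big(|a_\kappa(z)|+\frac{C\varepsilon\ell}\eta\Big)^2+\frac C\eta\big(\varepsilon^2\ell^2+e^{-\eta\ell}\big)\Big].\tag{6.1}$$

**(a)** The measure of $A_t$ is supported in $\operatorname{Im}\lambda\le2$. There $K(i\eta,\lambda)\le\eta^{-1}+C\eta^{-3}$ for large $\eta$. Taking $z=i\eta$ with $\eta=v^{1/4}$ in (6.1) and (2.5), we find

$$|\mu_{A_t}|\ge2\kappa^2-C(\eta^{-2}+\varepsilon\ell+\eta^2/v)\ge2\kappa^2-Cv^{-1/2}.$$

For finite $t$ we have $|\mu_{A_t}|=\|u_j(t)\|^2$. Since $\sum_j\kappa_j^2=1$, conservation of mass gives the matching upper bounds. By (4.1), the upper bound also holds for $t=\infty$.

**(b)** Let $A$ be any locally uniform limit of functions $A_t$ as $v\to\infty$, where $t\in[t_*,\infty]$ may vary. By (6.1), $|A|\le|a_\kappa|$. By (a) and (2.5), $|A-1|\le2\kappa^2/\eta$.

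So $A/a_\kappa$ is bounded by $1$, tends to $1$ at $i\infty$, and satisfies $-\log|A/a_\kappa|(i\eta)=o(1/\eta)$. The proof of Lemma 2.1(i) gives $A=a_\kappa$. Thus $A_t\to a_\kappa$ locally uniformly, uniformly in $t\in[t_*,\infty]$.

If $\kappa>\frac12$, Hurwitz's theorem gives exactly one zero near $i(2\kappa-1)$. By (6.1), $|A_t(i(2\kappa-1))|\le C\varepsilon\ell$. So this zero is within $C\varepsilon\ell$ of that point.

**(c)** The measures of $A_\infty$ converge weakly to that of $a_\kappa$. Indeed, any vague limit has the correct interior atoms by Hurwitz's theorem. It has the correct potential (2.5) for $\eta>2$, and hence the correct boundary part. The total masses converge by (a).

It follows that there is $\beta=\beta(v)\to0$ with two properties. First, apart from the atom at $z_j$ when $\kappa>\frac12$, the measure $\mu$ gives mass at most $\beta$ to every vertical line. Second, $\sup_{t\ge t_*}\|u_j(t)\|^2-|\mu|\le\beta$.

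Consider a decomposition (1.3). A profile whose spectrum does not contain $z_j$ has mass at most $\beta$. For positive slopes this follows from (4.4). For slope $0$ it follows from (4.1), (4.3) and Lemma 4.1. By Lemma 2.2, such a profile has amplitude at most $\beta/2$. This settles the case $\kappa\le\frac12$.

If $\kappa>\frac12$, exactly one profile $w$ has $z_j$ in its spectrum. By Lemma 2.2, it is within $\beta/2$ of the soliton with spectrum $\{z_j\}$ and norming constant $b_j^w$.

Let $A^>\in\mathcal A$ have measure $\mu|_{\{\operatorname{Re}>\operatorname{Re}z_j\}}$. By (2.5), near $z_j$ we have

$$A_+=A^>\,(1+O(\beta)),\qquad a_w=\frac{z-z_j}{z-\bar z_j}\,(1+O(\beta)).$$

Since $A_+/A_-=A_+^2a_w/d$, formula (4.11) becomes

$$b_j^w=b\,(1+O(\beta))\lim_ke^{2i\theta(p_k;z_j)},$$

where $b\ne0$ does not depend on the sequence. Let $\Sigma_j$ be the soliton (2.6) with spectrum $\{z_j\}$ and this $b$. Then

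$$\limsup_k\|w(\cdot-x_k)-\Sigma_j(t_k)\|_\infty\le C\beta.$$

The profiles separate, and $w^0$ vanishes at infinity. So the double limit in (c) is at most $C\beta$. ∎

## 7. Proof of Theorem 3

Let $M=\|u\|^2$. The conserved energy satisfies

$$2E=\|u'\|^2+2q|u(0)|^2-\|u\|_4^4=v^2M+O(1).$$

Put $\nu=q/N$, $\varphi=1-e^{-2\nu x}$ and $h=e^{-\nu x}u$. Integrals are summed over the edges unless an index is shown. Define

$$I(t)=\int\varphi\operatorname{Im}(\bar uu'),\qquad D(t)=\|h'\|^2+q|u(0)|^2.$$

**Step 1: $I$ increases.** The localized virial identity reads

$$I'=\int\Big(\varphi'|u'|^2+\tfrac14\varphi''(|u|^2)'-\tfrac12\varphi'|u|^4\Big)+q\varphi'(0)|u(0)|^2.$$

It follows by integration by parts for data in the operator domain, and extends to finite-energy solutions by approximation, as in [GO]. Substituting $u=e^{\nu x}h$ gives

$$I'=2\nu\Big(\|h'\|^2+\big(q-\tfrac{N\nu}2\big)|u(0)|^2-\tfrac12P\Big),\qquad P=\int e^{2\nu x}|h|^4.$$

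We bound $P$ by a device from [KMM]. Integrating by parts and dropping a negative boundary term,

$$P\le\frac2\nu\int e^{2\nu x}|h|^3|h'|\le\frac2\nu\|u\|_\infty P^{1/2}\|h'\|.$$

By (5.1), $P\le Cv^{-1}\|h'\|^2$. For large $v$ we conclude that

$$I'\ge\nu D.\tag{7.1}$$

**Step 2: an upper bound for $I$.** Put $\nabla=\partial_x-iv\varphi$ and $X=\|\nabla u\|^2$. Since $\big||u|'\big|\le|\nabla u|$, we have $\|u\|_4^4\le CX^{1/2}$. Therefore

$$X=\|u'\|^2-2vI+v^2\|\varphi u\|^2\le C+CX^{1/2}+2v(vM-I).$$

Thus, at all times,

$$0\le\tfrac12X\le C+2v(vM-I).\tag{7.2}$$

In particular $I\le vM+C\varepsilon$.

**Step 3: $I$ is almost maximal at $t_*$.** Let $J(f)=\operatorname{Im}\int\varphi\bar f\,\nabla f$, so that

$$vM-I=v\int(1-\varphi^2)|u|^2-J(u).$$

At $t_*$ the first term is $O(\varepsilon^3\ell^4)$, by (5.3).

Up to a constant phase and negligible terms, $u^a(t_*)=Ge^{ivx}$, and $\varphi$ may be replaced by $1$ on it. Hence $\|\nabla(\varphi u^a)\|\le C$ and

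$$J(u^a)=2\varepsilon\operatorname{Im}\int\overline{G^1}G^0_x+O(\varepsilon^2\ell^2).$$

Each $G^1_j$ is a constant times $\tau s_-^3$, plus a term bounded in $L^2$. Since $\int_{\mathbb R}s^3s'=0$, we get $J(u^a)=O(\varepsilon)$.

Integrating by parts, with $\varphi(0)=0$,

$$|J(u)-J(u^a)|\le\|r\|\big(\|\nabla u\|+\|\nabla(\varphi u^a)\|\big)\le C\varepsilon^2\ell^2(1+X^{1/2}).$$

So $vM-I\le C\varepsilon+C\varepsilon^2\ell^2X^{1/2}$ at $t_*$. Inserting this in (7.2) gives $X(t_*)\le C$. Hence $I(t_*)\ge vM-C\varepsilon$.

**Step 4: conclusion.** By Steps 2 and 3, $I$ increases by at most $C\varepsilon$ after $t_*$. Since $\nu$ is comparable to $v$, (7.1) gives

$$\int_{t_*}^\infty D\,dt\le Cv^{-2}.\tag{7.3}$$

On $[0,2/v]$ the weight $e^{\nu x}$ is bounded, and

$$\int_0^{2/v}|u|^2\le C\big(v^{-1}|u(0)|^2+v^{-2}\|h'\|^2\big)\le Cv^{-2}D.$$

Also $\operatorname{Im}(\bar uu')=e^{2\nu x}\operatorname{Im}(\bar hh')$. With $\rho$ as in Lemma 5.1, put $M_j(t)=\int\rho(vx)|u_j|^2$. Then

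$$|M_j'|\le Cv\cdot v^{-1}D^{1/2}\cdot D^{1/2}=CD.$$

By (7.3), each $M_j$ converges and varies by $O(v^{-2})$ on $[t_*,\infty)$.

By Lemma 5.1 and (5.3), $M_j(t_*)=2\kappa_j^2+O(v^{-2})$. The remaining mass $M-\sum_jM_j(t)$ is therefore $O(v^{-2})$ for all $t\ge t_*$. This proves the stated bound.

Finally, for fixed $v$, the mass in any bounded part of the graph is at most a constant times $D$. So it is integrable in time. A smoothly localized mass is Lipschitz in time by (5.1), and hence tends to zero. Thus $u(t)\to0$ locally in $L^2$, and locally uniformly by the $H^1$ bound. It follows that $\|u_j(t)\|^2-M_j(t)\to0$, so the limits exist. ∎
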